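\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Pc}{\mathcal P}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\dsum}{dsum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\pth}{path}

\title{Near-Linear Time Decoding of Explicit $\eps$-balanced Codes\\
up to the Johnson Bound}
\author{Claude}
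\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Ta-Shma [STOC 2017] constructed explicit $\eps$-balanced binary codes of rate
$\eps^{2+o(1)}$, close to the Gilbert--Varshamov bound. Two kinds of decoders
are known at this rate. The near-linear time ones stop far short of the Johnson
bound and depend superpolynomially on $1/\eps$. The one that reaches the Johnson
bound uses an SDP hierarchy, and the exponent of its running time depends on
$\eps$.

We remove this trade-off. For every dimension and every $\eps\le 1/4$, constant
or not, we give an explicit $\eps$-balanced linear code of rate
$\eps^2\cdot 2^{-O(\sqrt{\log(1/\eps)\log\log(1/\eps)})}$. Writing $N$ for its
block length, the code can be
\begin{itemize}
\item list decoded up to the Johnson radius $1/2-\sqrt\eps/2$ in randomized time
$N\cdot\poly(\log(N)/\eps)$;
\item list decoded up to the same radius in deterministic time $\poly(N)$;
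\item uniquely decoded in randomized time $N\cdot\polylog(N)$.
\end{itemize}
All exponents are absolute constants, and the last two bounds hide no dependence
on $\eps$.

The main step is a general reduction. A direct sum code can be decoded up to the
Johnson bound whenever its bias amplification also works for matrices. The
algorithm solves a single semidefinite program of near-linear size, and uses
neither splittability nor the Sum-of-Squares hierarchy.

\section{Introduction}\label{sec:intro}

A binary code is $\eps$-balanced if any two of its codewords are at relative
distance between $1/2-\eps/2$ and $1/2+\eps/2$. The Gilbert--Varshamov (GV)
bound shows that such codes exist with rate $\Omega(\eps^2)$, and
Ta-Shma~\cite{TS17} constructed explicit ones of rate $\eps^{2+\beta}$, where
$\beta\to0$ as $\eps\to0$.

Jeronimo, Quintana, Srivastava and Tulsiani~\cite{JQST20} gave the first decoder
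for codes of this quality. Their main theorem provides unique decoding in time
$N^{O_\eps(1)}$, with $\beta=O(\log(1/\eps)^{-1/6})$. Later work improved
either the time or the radius. Jeronimo, Srivastava and Tulsiani~\cite{JST21}
obtained time $\widetilde O_\eps(N)$, at a radius well below the Johnson bound.
Richelson and Roy~\cite{RR23} reached the Johnson bound, in time
$N^{O_\eps(1)}$. For vanishing $\beta$, none of these running times is
polynomial in $1/\eps$. This leads to the following question.
\begin{center}
\emph{Can explicit codes near the GV bound be decoded up to the Johnson bound\\
in time near-linear in $N$ and polynomial in $1/\eps$?}
\end{center}
We show that they can. Throughout, $L=\log_2(1/\eps)$.

\begin{theorem}[List Decoding]\label{thm:main}
For every integer $k\ge1$ and every $\eps\in(0,1/4]$, there is an explicit
binary linear code $\Cc_{k,\eps}$ of dimension $k$ and block length $N$ such that
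\begin{enumerate}
\item[(i)] $\Cc_{k,\eps}$ is $\eps$-balanced;
\item[(ii)] its rate is at least $\eps^2\cdot2^{-O(\sqrt{L\log L})}$, that is,
$\beta=O(\sqrt{(\log L)/L})$;
\item[(iii)] it can be list decoded within radius $1/2-\sqrt\eps/2$, with lists of
size at most $2/\eps$, by a randomized algorithm running in time
$N\cdot\poly(\log(N)/\eps)$, and by a deterministic algorithm running in time
$\poly(N)$.
\end{enumerate}
\end{theorem}

For unique decoding, the dependence on $\eps$ can be removed altogether.

\begin{theorem}[Unique Decoding]\label{thm:unique}
The same code can be list decoded within radius $1/4$ by a randomized algorithm
running in time $N\cdot\polylog(N)$. In particular, it can be uniquely decoded
from fewer than a $(1-\eps)/4$ fraction of errors in this time.
\end{theorem}

All constants in these statements are absolute. Thus the theorems also apply when
$\eps$ is polynomially or exponentially small in $k$. Like the codes
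of~\cite{JQST20}, ours are variants of Ta-Shma's construction.

Two problems are posed in~\cite{JQST20}. The first is to make the exponent of the
running time independent of $\eps$ when $\beta$ vanishes. It was solved for
constant $\eps$ in~\cite{JST21}, and the theorems above solve it for all $\eps$.
The second is to list decode from radius $1/2-\eps/2$ at rate $\eps^{2+o(1)}$.
\emph{We do not solve this second problem, nor do we reach the exact GV rate
$\Omega(\eps^2)$.} At radius $1/2-b$ our rate is $b^{4+o(1)}$. The concatenated
codes of Guruswami and Rudra~\cite{GR06} have the better rate $\Omega(b^3)$ at that
radius, although they are not known to be near the GV bound. We have also made no
attempt to optimize the exponents in our running times, which are large.

\medskip\noindent\textbf{Direct sums and matrices.}\enspace
Write bits as $\pm1$. The direct sum of a base code $\Cc_0\subseteq\pmo^n$ over a
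collection $W\subseteq[n]^\ell$ replaces each codeword $x$ by the word
$(x_{w_1}\cdots x_{w_\ell})_{w\in W}$. One chooses $W$ so that these products are
nearly unbiased whenever $x$ has bias bounded away from $1$. The decoders
of~\cite{AJQST20,JQST20,JST21} need a second property of $W$, called
splittability, and their radius is limited by its strength.

We ask instead that $W$ reduce the bias of products of \emph{matrices}. Jeronimo,
Mittal, Roy and Wigderson~\cite{JMRW} showed that Ta-Shma's analysis extends to
this setting, and used the extension to construct expanders. Our main
contribution, Theorem~\ref{thm:decoder}, is that this property also implies fast
decoding up to the Johnson bound.

\medskip\noindent\textbf{Known results near the GV bound.}\enspace
Table~\ref{tab:results} lists the results closest to ours. Blanc and
Doron~\cite{BD22} improved the rate of near-linear time decodable codes, with a
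construction that is randomized, or conditional on certain explicit hypergraphs.
Hsieh, Mohanty and Zhang~\cite{HMZ26} gave a simpler construction of rate
$\eps^{2+o(1)}$. The best explicit rate that we know of is due to Cohen and
Cohen~\cite{CC26}, who reuse the registers of Ta-Shma's walk according to a Gray
code. We use their schedule. Our rate is of the same order as theirs, up to
logarithmic factors in the exponent, and we do not claim to improve on it.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Reference & $\log(\eps^2/\text{rate})$ & Explicit & Decoding radius & Time\\
\hline
\cite{TS17} & $\widetilde O(L^{2/3})$ & yes & -- & --\\
\cite{JQST20} & $O(L^{5/6})$ & yes & $1/2-2^{-\Theta(L^{1/6})}$ & $N^{O_\eps(1)}$\\
\cite{JST21} & $O(L^{5/6})$ & yes & $1/2-2^{-\Theta(L^{1/6})}$ & $\widetilde O_\eps(N)$\\
\cite{BD22} & $L^{1/2+o(1)}$ & conditional & unique decoding & $\widetilde O_\eps(N)$\\
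\cite{RR23} & $o(L)$ & yes & Johnson & $N^{O_\eps(1)}$\\
\cite{CC26} & $\widetilde O(L^{1/2})$ & yes & -- & --\\
\hline
Theorem~\ref{thm:main} & $O(\sqrt{L\log L})$ & yes & Johnson & $N\poly(\log(N)/\eps)$\\
Theorem~\ref{thm:unique} & $O(\sqrt{L\log L})$ & yes & $1/4$ & $N\polylog(N)$\\
\hline
\end{tabular}
\caption{Binary $\eps$-balanced codes of rate $\eps^{2+o(1)}$. The near-linear
time algorithms are randomized.}\label{tab:results}
\end{table}

\medskip\noindent\textbf{Related techniques.}\enspace
Covering a whole list by one solution of a convex program is an idea of Alev et
al.~\cite{AJQST20}. Reaching the Johnson bound by applying the proof of distance
to that solution is an idea of~\cite{RR23}. The convex set that we use is the one
underlying completely bounded multilinear forms~\cite{CS87}, and its description
by a chain of Gram matrices is familiar from quantum query
complexity~\cite{BSS03,GL19}. We optimize over it by matrix multiplicative
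weights with random sketches, following Arora and Kale~\cite{AK07}. Penalizing the
consistency constraints of such a chain and then rounding is modelled on the
algorithm of Gutoski and Wu~\cite{GW13} for quantum games. To our knowledge, these
relaxations have not been used for decoding before.

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Codes}

A linear code is a subgroup of $\pmo^n$ under coordinatewise multiplication. The
bias of a word $x$ is $|\E_v x_v|$. A linear code is $\eps$-balanced exactly when
all its codewords other than the all-ones word have bias at most $\eps$. For real
functions on a finite set we write $\ip fg=\E[fg]$ and
$\norm f_2=\ip ff^{1/2}$. Two words are within distance $(1-b)/2$ exactly when their
inner product is at least $b$.

A code is explicit if a generator matrix, and the tables used by its decoders, can
be computed deterministically in time $\poly(N)$. Decoding times exclude this
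one-time computation and refer to the word RAM. Randomized decoders return the
correct list with probability at least $2/3$. They never return a codeword outside
the list, so repetition reduces the error.

The following ingredients are standard (see Appendix~\ref{app:explicit}).

\begin{fact}[Base Code and Outer Graph]\label{fact:base}
There are absolute constants $\eta\in(0,1/10)$ and $d_0$, a power of two, such that
for every $k$ there are $n=O(k)$ and the following explicit objects.
\begin{enumerate}
\item[(a)] A $(1-\eta)$-balanced linear code $\Cc_0\subseteq\pmo^n$ of dimension
$k$. Its decoder runs in time $O(n)$, returns a codeword or fails, and corrects
any $2\eta$ fraction of errors.
\item[(b)] Permutations $\pi_1,\dots,\pi_{d_0}$ of $[n]$ such that
$A_G=\E_iP_i$ is symmetric and $\norm{A_G-J}\le\eta/4$. Here $P_i$ is the
permutation matrix with ones in positions $(v,\pi_i(v))$, and $J$ has all entries
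$1/n$.
\end{enumerate}
\end{fact}

We fix these objects, and let $G$ be the graph with walk matrix $A_G$.

\subsection{Direct Sum Lifts}

A \emph{collection} is a multiset $W\subseteq[n]^\ell$ of size $N$. Repeated tuples
count as different coordinates. It is \emph{regular} if, for a uniform $w\in W$,
each $w_j$ is uniform on $[n]$. Its \emph{degree} is $D=N/n$. For $x\in\pmo^n$,
define $\dsum_W(x)\in\pmo^W$ by $\dsum_W(x)(w)=x_{w_1}\cdots x_{w_\ell}$.

\begin{definition}[Matrix Parity Sampler]\label{def:sampler}
A collection $W\subseteq[n]^\ell$ is an \emph{$\eps$-matrix parity sampler} if, for
every $r$ and all orthogonal $r\times r$ matrices $U_{j,v}$
($j\in[\ell]$, $v\in[n]$),
\[
\max_j\Big\lVert\E_{v\in[n]}U_{j,v}\Big\rVert\le1-\eta
\quad\Longrightarrow\quad
\Big\lVert\E_{w\in W}U_{1,w_1}U_{2,w_2}\cdots U_{\ell,w_\ell}\Big\rVert\le\eps .
\]
\end{definition}

This is the operator amplification property of~\cite{JMRW}, written with a separate
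function for each layer $j$.

\begin{lemma}[Johnson Bound]\label{lem:johnson}
Let $W$ be an $\eps$-matrix parity sampler with $\eps<1$. Then $\dsum_W(\Cc_0)$ is
an $\eps$-balanced linear code of dimension $k$. If $b>\sqrt\eps$ and
$y\in[-1,1]^W$, then at most $1/(b^2-\eps)$ words $x\in\Cc_0$ satisfy
$\ip y{\dsum_W(x)}\ge b$.
\end{lemma}

\begin{proof}
The map $\dsum_W$ is a homomorphism. Taking $r=1$ and $U_{j,v}=x_v$ gives the bound
on the bias, and hence injectivity. If $x_1,\dots,x_K$ are distinct words as in the
statement, then
$K^2b^2\le\norm{\sum_i\dsum_W(x_i)}_2^2\le K+K^2\eps$.
\end{proof}

\subsection{Linear Algebra Conventions}

All matrices are real. We write $\norm\cdot$, $\norm\cdot_F$ and $\norm\cdot_1$ for
the operator, Frobenius and trace norms, without normalization. A density matrix is
a positive semidefinite matrix of trace one. Products are written from left to
right in the order of the layers. Identity factors in tensor products are omitted.

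\section{Proof Overview}\label{sec:overview}

Suppose that we are given $y$ and want every $x\in\Cc_0$ for which
$\varphi=\dsum_W(x)$ satisfies $\ip y\varphi\ge b$, where $b^2>\eps$.

\paragraph{Covering the list by a matrix product.}
Let $\mathcal Q$ be the set of functions on $W$ of the form
\[
\Psi(w)=e^{\mathsf T}U_{1,w_1}\cdots U_{\ell,w_\ell}f ,
\]
with unit vectors $e,f$ and orthogonal matrices of any dimension. This set contains
every codeword, and taking block-diagonal matrices shows that it is convex. If
$\Psi$ is the point of $\mathcal Q$ nearest to $2by$, then
$\ip{\Psi-2by}{\varphi-\Psi}\ge0$. For each $\varphi$ in the list this gives
\[
\ip\Psi\varphi\ \ge\ \norm\Psi_2^2-2b\norm\Psi_2+2b^2\ \ge\ b^2\ >\ \eps .
\]
The left side is a matrix coefficient of the average over $W$ of products of the
orthogonal matrices $x_vU_{j,v}$. By Definition~\ref{def:sampler}, some layer $j$
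must have $\norm{\E_vx_vU_{j,v}}>1-\eta$. A correlation of $b^2$ on the long code
has thus become a correlation close to $1$ on the base code.

\paragraph{Finding the matrices.}
Consider the vectors $e^{\mathsf T}U_{1,w_1}\cdots U_{j,w_j}$ for $w\in W$. In going
from layer $j-1$ to layer $j$, the $D$ vectors with $w_j=v$ are all rotated by the
same matrix, so their Gram matrix is unchanged. Conversely, equality of these Gram
matrices implies that a suitable rotation exists. Hence $\mathcal Q$ is described
by $\ell$ positive semidefinite matrices and constraints on $D\times D$ blocks.
This program is sparse enough to be solved approximately in near-linear time, with
matrices $U_{j,v}$ of dimension $r=\poly(\log(N)/\eps)$.

\paragraph{From matrices to codewords.}
If we knew the top singular vectors of $\E_vx_vU_{j,v}$, we could read off most bits
of $x$. A matrix Chernoff bound shows that this average is approximated by
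$O(\log r)$ of its terms. We guess the corresponding bits of $x$, which costs only a
factor $\poly(r)$.

\paragraph{The construction.}
We need a matrix parity sampler of degree $\eps^{-2-o(1)}$, with a constant
threshold $1-\eta$. As in~\cite{BT11,TS17}, a walk on a small inner graph supplies
the edge labels for a walk on $G$. The labels are read from $s$ registers.
Following~\cite{CC26}, we schedule the registers so that every interval of time
uses some register exactly once, and then $s$ registers suffice for $2^s-1$ steps.
We take the registers to be digits in a cyclic subgroup of
$\mathrm{PSL}_2(\mathbb F_q)$. This allows the inner graph to be Ramanujan, so that
each step loses only a constant factor.

\section{The Construction}\label{sec:construction}

\subsection{Reading the Base Code}

For $v\in[n]$ and a label $h\in[d_0]^a$, let $\pth(v,h)=(v_1,\dots,v_a)$, where
$v_0=v$ and $v_i=\pi_{h_i}(v_{i-1})$. Given orthogonal matrices $U_{i,v}$, let
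$\widehat U_i$ be the block-diagonal operator on $\R^n\otimes\R^r$ with blocks
$U_{i,v}$. Define the orthogonal operator
\[
R_h=P_{h_1}\widehat U_1P_{h_2}\widehat U_2\cdots P_{h_a}\widehat U_a .
\]
The only nonzero block in its row $v$ is in column $v_a$, and equals
$U_{1,v_1}\cdots U_{a,v_a}$.

\begin{lemma}\label{lem:read}
If $a$ is even and $\norm{\E_vU_{i,v}}\le1-\eta$ for every $i$, then
$\norm{\E_hR_h}\le(1-\eta/2)^{a/2}$.
\end{lemma}

\begin{proof}
We have $\E_hR_h=A_G\widehat U_1\cdots A_G\widehat U_a$, and
\[
A_G\widehat U_iA_G=J\otimes\E_vU_{i,v}+J\widehat U_i(A_G-J)+(A_G-J)\widehat U_iA_G .
\]
So $\lVert A_G\widehat U_iA_G\rVert\le1-\eta/2$. Apply this bound for each odd $i$.
\end{proof}

\subsection{The Inner Graph and Its Registers}

Fix integers $a,s\ge1$ with $a$ even, and let $m=d_0^a$. Let $Z$ be a finite group
containing an element $\omega$ of order $m^s$. Let $\Sigma$ be a symmetric multiset
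of $d$ elements of $Z$. On functions on $Z$, define
$(A_HF)(z)=\E_{g\in\Sigma}F(zg)$, and let $\Pi$ be the orthogonal projection onto
the constants. We assume that
\begin{equation}\label{eq:inner}
\norm{A_H-\Pi}\le\lambda\qquad\text{and}\qquad(1-\eta/2)^{a/2}\le\lambda .
\end{equation}

Choose a representative $\bar z$ of each coset $\langle\omega\rangle z$. Every $z$ is
uniquely $\omega^c\bar z$ with $0\le c<m^s$. For $i\in[s]$, the \emph{register}
$h_i(z)$ is the $i$-th least significant digit of $c$ in base $m$, viewed as a label
in $[d_0]^a$. For $0\le i\le s$, put
\[
K_i=\langle\omega^{m^i}\rangle,\qquad(\Pi_iF)(z)=\E_{\kappa\in K_i}F(\kappa z).
\]
Each $\Pi_i$ is an orthogonal projection with $\Pi_i\Pi=\Pi\Pi_i=\Pi$. It commutes
with $A_H$, because left and right multiplication commute. Moreover:
\begin{enumerate}
\item[(R1)] Left multiplication by an element of $K_i$ preserves $h_1,\dots,h_i$.
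\item[(R2)] For each $z$ and a uniform $\kappa\in K_{i-1}$, the label
$h_i(\kappa z)$ is uniform.
\end{enumerate}

\subsection{The Walks}

For $j\ge1$, let $\lev(j)$ be one more than the exponent of $2$ in $j$. This is the
sequence $1,2,1,3,1,2,1,4,\dots$. Between two integers of the same level lies one of
higher level. Thus every interval of positive integers has a unique element of
maximum level.

\begin{definition}[The Collection $W$]\label{def:walks}
Let $1\le t<2^s$. Let $a_0$ be the least even integer with
$(1-\eta/2)^{a_0/2}\le1/32$. An element of $W$ is specified by
\[
v\in[n],\qquad z_1\in Z,\qquad g_1,\dots,g_{t-1}\in\Sigma,\qquad h\in[d_0]^{a_0}.
\]
Set $z_{j+1}=z_jg_j$. The corresponding tuple is the path from $v$ whose label is
the concatenation of
\[
h_{\lev(1)}(z_1),\ h_{\lev(2)}(z_2),\ \dots,\ h_{\lev(t)}(z_t),\ h .
\]
We call its last $a_0$ vertices the \emph{tail}.
\end{definition}

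The tail is needed only for Theorem~\ref{thm:unique}. The collection has arity
$\ell=ta+a_0$ and degree $D=|Z|\,d^{t-1}d_0^{a_0}$. It is regular: once the other
choices are fixed, each vertex of the tuple is the image of $v$ under a permutation.

\begin{lemma}[Spectral Analysis]\label{lem:spectral}
Under~\eqref{eq:inner}, $W$ is a $(2\lambda)^t$-matrix parity sampler.
\end{lemma}

\begin{proof}
Fix matrices satisfying the hypothesis of Definition~\ref{def:sampler}. Let
$R^{(j)}_h$ be the operator $R_h$ formed from the $j$-th group of $a$ layers, and let
$R^{\rm tail}_h$ be the one formed from the last $a_0$ layers. On
$\R^Z\otimes\R^n\otimes\R^r$, let $\mathbf R_j$ be block-diagonal with respect to
$z$, with block $R^{(j)}_{h_{\lev(j)}(z)}$. Put
\[
M=\mathbf R_1A_H\mathbf R_2A_H\cdots A_H\mathbf R_t .
\]
The matrix $\E_wU_{1,w_1}\cdots U_{\ell,w_\ell}$ is the compression of
$M\cdot\E_hR^{\rm tail}_h$ to the vectors that are constant in $(z,v)$. The factor
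$\E_hR^{\rm tail}_h$ is a contraction that commutes with $\Pi$. It therefore suffices
to bound $\norm{\Pi M\Pi}$.

Write each $A_H$ as $\Pi+B$, where $\norm B\le\lambda$. This expands $\Pi M\Pi$ into
$2^{t-1}$ terms. Each term is a product of segments
\[
\Pi\,\mathbf R_{j_1}B\,\mathbf R_{j_1+1}B\cdots B\,\mathbf R_{j_2}\,\Pi ,
\]
whose intervals $[j_1,j_2]$ partition $[t]$. Consider one segment. Let $j^*$ be the
element of maximum level in its interval, and let $i=\lev(j^*)$. All other $j$ in the
interval have level at most $i-1$, so by (R1) their operators $\mathbf R_j$ commute
with $\Pi_{i-1}$. So does $B$. Since $\Pi=\Pi\Pi_{i-1}=\Pi_{i-1}\Pi$, we can move a
copy of $\Pi_{i-1}$ inward from each end until it meets $\mathbf R_{j^*}$. By (R2),
\[
\Pi_{i-1}\mathbf R_{j^*}\Pi_{i-1}=\Pi_{i-1}\otimes\E_hR_h^{(j^*)} ,
\]
and this has norm at most $\lambda$ by Lemma~\ref{lem:read} and~\eqref{eq:inner}.
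The segment also contains $j_2-j_1$ copies of $B$, so its norm is at most
$\lambda^{j_2-j_1+1}$. Hence each of the $2^{t-1}$ terms has norm at most
$\lambda^t$.
\end{proof}

The parameters are chosen in Section~\ref{sec:params}, with the following outcome.

\begin{lemma}[Explicit Samplers]\label{lem:params}
For every $\eps\in(0,1/4]$, Definition~\ref{def:walks} can be instantiated in time
$\poly(N)$ so that $W$ is a regular $\eps$-matrix parity sampler with $\ell=O(L)$ and
\[
\eps^{-2}\le D\le\eps^{-2}\cdot2^{O(\sqrt{L\log L})}.
\]
\end{lemma}

\section{Decoding Matrix Parity Samplers}\label{sec:decoding}

The following theorem makes no use of the particular construction above.

\begin{theorem}[General Decoder]\label{thm:decoder}
Let $W\subseteq[n]^\ell$ be a regular $\eps$-matrix parity sampler of size $N$ and
degree $D$. Let $b\in(\sqrt\eps,1]$ and $\gamma=b^2-\eps$. Given $y\in[-1,1]^W$, the
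list
\[
\mathcal L=\{x\in\Cc_0:\ip y{\dsum_W(x)}\ge b\}
\]
can be computed in randomized time $N\cdot\poly(D\ell\log(N)/\gamma)$, and in
deterministic time $\poly(N\ell/\gamma)$.
\end{theorem}

\subsection{List Decoding via Covering and Extraction}

We use two lemmas. The first is proved in Section~\ref{sec:cover}. It requires no
pseudorandomness of $W$.

\begin{lemma}[Covering]\label{lem:cover}
Let $W\subseteq[n]^\ell$ be regular, $y\in[-1,1]^W$, and $b,\gamma\in(0,1]$. In time
$N\cdot\poly(D\ell\log(N)/\gamma)$, a randomized algorithm computes $T$ families
$(U_{j,v})_{j\in[\ell],v\in[n]}$ of orthogonal $r\times r$ matrices, where
$T,r\le\poly(D\ell\log(N)/\gamma)$. With probability at least $9/10$, for every
$x\in\pmo^n$ with $\ip y{\dsum_W(x)}\ge b$, one of the families satisfies
\[
\Big\lVert\E_{w\in W}(x_{w_1}U_{1,w_1})\cdots(x_{w_\ell}U_{\ell,w_\ell})\Big\rVert
\ge b^2-\gamma/2 .
\]
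With $r=N+1$, such families can be computed deterministically in time
$\poly(N\ell/\gamma)$.
\end{lemma}

\begin{lemma}[Extraction]\label{lem:extract}
Let $U_1,\dots,U_n$ be orthogonal $r\times r$ matrices, and let $\delta\in(0,1/2]$.
Call $x\in\Cc_0$ \emph{heavy} if $\norm{\E_vx_vU_v}>1-\eta$. In time
$n\cdot\poly(r/\delta)$, one can compute a random set of $\poly(r/\delta)$ codewords
that contains each fixed heavy $x$ with probability at least $1-\delta$. A set
containing all heavy codewords can be computed deterministically in time $\poly(nr)$.
\end{lemma}

\begin{proof}
Take a stationary random walk $v_1,\dots,v_\mu$ on $G$, with
$\mu=O(\log(r/\delta))$. For every $u\in\pmo^\mu$, do the following.
\begin{enumerate}
\item Form $M_u=\frac1\mu\sum_iu_iU_{v_i}$.
\item Find unit vectors $e,f$ with $e^{\mathsf T}M_uf\ge\norm{M_u}-\eta/4$.
\item Run the decoder of $\Cc_0$ on the signs of the numbers $e^{\mathsf T}U_vf$,
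for $v\in[n]$, and keep any codeword that it returns.
\end{enumerate}
Since $2^\mu=\poly(r/\delta)$, this takes the stated time.

Fix a heavy $x$, and let $M=\E_vx_vU_v$. Apply the matrix expander Chernoff bound
(Fact~\ref{fact:chernoff}) to
\[
F(v)=\frac12\begin{pmatrix}0&x_vU_v-M\\(x_vU_v-M)^{\mathsf T}&0\end{pmatrix}.
\]
It shows that, with probability at least $1-\delta$, the guess $u_i=x_{v_i}$ has
$\norm{M_u-M}\le\eta/4$. For this guess,
\[
\E_v\,x_v\,e^{\mathsf T}U_vf=e^{\mathsf T}Mf\ge\norm M-3\eta/4>1-7\eta/4 .
\]
Every term in the average is at most $1$. Hence fewer than a $7\eta/4$ fraction of the
terms are nonpositive, and the decoder returns $x$.

For the deterministic version, take $\delta=1/2$ and try all
$nd_0^{\mu-1}=n\poly(r)$ walks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decoder}]
Run Lemma~\ref{lem:cover}. Apply Lemma~\ref{lem:extract}, with $\delta=\gamma/10$, to
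each layer of each family. Return the candidates that belong to $\mathcal L$; each
candidate can be checked with $O(N\ell)$ operations.

Suppose that the covering succeeds, and let $x\in\mathcal L$. The matrices
$x_vU_{j,v}$ are orthogonal, and $b^2-\gamma/2>\eps$. By
Definition~\ref{def:sampler}, $x$ is heavy for some layer of some family. It is
therefore missed with probability at most $\gamma/10$. Lemma~\ref{lem:johnson} gives
$|\mathcal L|\le1/\gamma$, so the total failure probability is at most $1/5$. The
deterministic versions of the two lemmas give the deterministic algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $W$ from Lemma~\ref{lem:params} with $\eps/2$ in place of $\eps$, and let
$\Cc_{k,\eps}=\dsum_W(\Cc_0)$. Lemma~\ref{lem:johnson} and $n=O(k)$ give (i), (ii)
and the list size. Apply Theorem~\ref{thm:decoder} with $b=\sqrt\eps$ and
$\gamma=\eps/2$. The running times in (iii) follow because
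$D,\ell\le\poly(1/\eps)$ and $1/\eps\le N$.
\end{proof}

\subsection{Removing the Dependence on $\eps$}

At a constant radius, the tail of the walk lets us pass to an instance of constant
degree and arity.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Index $W$ by pairs $(u,h)$, where $u$ records the choices made before the tail and
$h\in[d_0]^{a_0}$. Let $v(u)$ be the last vertex before the tail. It is uniform on
$[n]$. Write $\chi_x(v,h)$ for the product of the bits of $x$ on $\pth(v,h)$. Then
\[
\dsum_W(x)(u,h)=\zeta_x(u)\,\chi_x(v(u),h)
\]
for a sign $\zeta_x(u)$ that does not depend on $h$.

Let $W'\subseteq[n]^{2a_0}$ consist of the concatenations of $\pth(v,h)$ and
$\pth(v,h')$, over all $v,h,h'$. It is regular and has constant degree. We claim that
it is a $1/32$-matrix parity sampler. Given $v$, the two halves of the tuple are
independent. So the average matrix product is $\E_vX_vY_v$, where $X_v$ and $Y_v$ are
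the average products over the two halves. Each $X_v$ is a contraction. For a unit
vector $f$, the vector $(Y_vf)_v$ is the image of the constant vector $(f)_v$ under
the operator $\E_hR_h$ of the second half. By Lemma~\ref{lem:read},
$\E_v|Y_vf|^2\le(1/32)^2$, and the claim follows.

Given $y\in\pmo^W$, compute with $O(N)$ operations the word
\[
y'(v,h,h')=\E_{u:\,v(u)=v}\,y(u,h)\,y(u,h')\ \in[-1,1].
\]
If $\dsum_W(x)$ is within distance $1/4$ of $y$, then by Cauchy--Schwarz,
\[
\ip{y'}{\dsum_{W'}(x)}=\E_u\Big(\E_hy(u,h)\chi_x(v(u),h)\Big)^2
\ge\ip y{\dsum_W(x)}^2\ge\frac14 .
\]
Apply Theorem~\ref{thm:decoder} to $W'$ and $y'$, with $b=1/4$ and $\gamma=1/32$. In
time $n\polylog(N)$ it returns at most $32$ candidates. Compare the encoding of each
with $y$. This takes $O(N\ell)$ operations, and $\ell=O(L)=O(\log N)$.
\end{proof}

\section{Proof of the Covering Lemma}\label{sec:cover}

\subsection{A Chain of Gram Matrices}

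Let $\Omega=W\cup\{*\}$, where $*$ is one extra index. For $j\in[\ell]$, the
\emph{blocks of layer $j$} are the sets $\{w:w_j=v\}$ for $v\in[n]$, together with
$\{*\}$. They partition $\Omega$ and have size at most $D$. For a symmetric
$\Omega\times\Omega$ matrix $X$, let $\Pc_j(X)$ be its block-diagonal part with
respect to this partition. Set $\Pc_{\ell+1}=\Pc_\ell$.

Define $\Psi_X\in\R^W$ by $\Psi_X(w)=2\sqrt N\,X(w,*)$. For $g\in\R^W$, let $C_g$ be
the symmetric matrix with $C_g(w,*)=C_g(*,w)=g(w)/\sqrt N$ and zeros elsewhere. Then
\begin{equation}\label{eq:star}
\tr(C_gX)=\ip g{\Psi_X},\qquad\norm{C_g}=\norm g_2,\qquad
\text{and hence}\quad\norm{\Psi_X}_2\le\norm X_1 .
\end{equation}
We measure errors at layer $j$ by the seminorm
\[
\nu_j(X)=\norm{\Pc_j(X)}_1+\norm{\Pc_{j+1}(X)}_1+\norm{\Psi_X}_2\ \le\ 3\norm X_1 .
\]

Each $x\in\pmo^n$ gives a chain of density matrices $\rho_j^x=u_ju_j^{\mathsf T}$,
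for $0\le j\le\ell$, where
\[
u_j(w)=\frac{x_{w_1}\cdots x_{w_j}}{\sqrt{2N}},\qquad u_j(*)=\frac1{\sqrt2}.
\]
The vector $u_0$ does not depend on $x$. On each block of layer $j$, the vectors $u_j$
and $u_{j-1}$ agree up to one sign. Therefore
\begin{equation}\label{eq:chain}
\Pc_j(\rho^x_j)=\Pc_j(\rho^x_{j-1})\quad(j\in[\ell]),\qquad
\Psi_{\rho_\ell^x}=\dsum_W(x).
\end{equation}

\subsection{Rounding}

We next turn any chain that nearly satisfies the block constraints into a matrix
product. Fix $r\ge D$ and a unit vector $e\in\R^r$, and let $V_0=u_0e^{\mathsf T}$.

\begin{lemma}[Rounding]\label{lem:round}
Let $V_1,\dots,V_\ell\in\R^{\Omega\times r}$ have Frobenius norm $1$. Put
\[
\sigma_j=V_jV_j^{\mathsf T}\quad(0\le j\le\ell),\qquad
\Gamma_j=\norm{\Pc_j(\sigma_j-\sigma_{j-1})}_1,\qquad\Gamma=\sum_{j=1}^\ell\Gamma_j .
\]
For $\xi\in(0,1)$, one can compute in time $N\ell\poly(r\log(N/\xi))$ orthogonal
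matrices $U_{j,v}$ such that, for every $x\in\pmo^n$,
\[
\Big\lVert\E_w(x_{w_1}U_{1,w_1})\cdots(x_{w_\ell}U_{\ell,w_\ell})\Big\rVert
\ge\ip{\Psi_{\sigma_\ell}}{\dsum_W(x)}-2\sqrt{\ell\Gamma}-2\ell\xi .
\]
\end{lemma}

\begin{proof}
Fix a block of layer $j$. Let $X$ and $Y$ be the restrictions of $V_{j-1}$ and $V_j$
to its rows. Since the block has at most $r$ rows, there are polar decompositions
$X=(XX^{\mathsf T})^{1/2}Q$ and $Y=(YY^{\mathsf T})^{1/2}Q'$ in which $Q$ and $Q'$
have orthonormal rows. Choose an orthogonal $U$ with $QU=Q'$. The
Powers--St{\o}rmer inequality (Fact~\ref{fact:ps}) gives
\[
\norm{XU-Y}_F^2=\norm{(XX^{\mathsf T})^{1/2}-(YY^{\mathsf T})^{1/2}}_F^2
\le\norm{XX^{\mathsf T}-YY^{\mathsf T}}_1 .
\]
An orthogonal $U$ minimizing the left side is obtained from a singular value
decomposition of $X^{\mathsf T}Y$. We compute one whose value of $\norm{XU-Y}_F$ is
within $\xi/(N+1)$ of the minimum. This defines $U_{j,v}$ for every $v$, and also
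$U_{j,*}$.

Let $\mathcal U_j$ be the linear map on $\R^{\Omega\times r}$ that multiplies each row
on the right by the matrix of its block. It preserves the Frobenius norm. Summing
over the blocks gives $\norm{\mathcal U_jV_{j-1}-V_j}_F\le\sqrt{\Gamma_j}+\xi$. Hence
$\widetilde V=\mathcal U_\ell\cdots\mathcal U_1V_0$ satisfies
\[
\lVert\widetilde V-V_\ell\rVert_F\le\sum_j\big(\sqrt{\Gamma_j}+\xi\big)
\le\sqrt{\ell\Gamma}+\ell\xi .
\]
Let $\widetilde\sigma=\widetilde V\widetilde V^{\mathsf T}$. Both $\widetilde V$ and
$V_\ell$ have Frobenius norm $1$, so by~\eqref{eq:star},
\[
\norm{\Psi_{\widetilde\sigma}-\Psi_{\sigma_\ell}}_2
\le\norm{\widetilde\sigma-\sigma_\ell}_1
\le2\lVert\widetilde V-V_\ell\rVert_F\le2\sqrt{\ell\Gamma}+2\ell\xi .
\]
Finally,
$\Psi_{\widetilde\sigma}(w)=e^{\mathsf T}U_{1,w_1}\cdots U_{\ell,w_\ell}f$ for the unit
vector $f=(U_{1,*}\cdots U_{\ell,*})^{\mathsf T}e$. Thus the operator norm in the
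statement is at least $\ip{\Psi_{\widetilde\sigma}}{\dsum_W(x)}$.
\end{proof}

\subsection{The Algorithm}

We run one copy of matrix multiplicative weights for each layer. Set
\[
\Lambda=\frac{4\ell}\gamma,\qquad\xi=\frac\gamma{16\ell\Lambda},\qquad
\alpha=\frac\xi{4\Lambda^2},\qquad
T=\Big\lceil\frac{\ln(N+1)}{\alpha\xi}\Big\rceil .
\]
Note that $\Lambda\ge4$. The dimension $r$ is the one supplied by
Lemma~\ref{lem:sketch} for accuracy $\xi$ and failure probability $1/(10\ell T)$.

\begin{algo}[Covering]\label{alg:cover}
Initialize $\Theta_1=\dots=\Theta_\ell=0$, and let $\sigma_0=u_0u_0^{\mathsf T}$.
Repeat the following $T$ times.
\begin{enumerate}
\item Let $\rho_j=e^{\Theta_j}/\tr e^{\Theta_j}$; this matrix is not computed. Using
Lemma~\ref{lem:sketch}, compute $V_j\in\R^{\Omega\times r}$ of Frobenius norm $1$ such
that $\sigma_j=V_jV_j^{\mathsf T}$ satisfies $\nu_j(\sigma_j-\rho_j)\le\xi$.
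\item Apply Lemma~\ref{lem:round} to $V_1,\dots,V_\ell$, and output the resulting
family.
\item For each $j$, compute a symmetric $S_j$, block-diagonal for layer $j$, with
\[
\norm{S_j}\le1\qquad\text{and}\qquad
\tr\big(S_j(\sigma_j-\sigma_{j-1})\big)\ge\Gamma_j-\xi .
\]
(Approximate the matrix sign of each block of $\sigma_j-\sigma_{j-1}$.)
\item Put $g=\Psi_{\sigma_\ell}-2by$, and define
\[
F_j=\Lambda(S_j-S_{j+1})\quad(j<\ell),\qquad F_\ell=\Lambda S_\ell+C_g .
\]
Replace each $\Theta_j$ by $\Theta_j-\alpha F_j$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
By a union bound, all $\ell T$ calls to Lemma~\ref{lem:sketch} succeed with
probability at least $9/10$. Assume that they do. Fix any $x$ such that
$\varphi=\dsum_W(x)$ has $\ip y\varphi\ge b$.

\emph{An upper bound on the average loss.} By~\eqref{eq:star}, $\norm g_2\le3$.
Consequently $\norm{F_j}\le2\Lambda$, and $|\tr(F_jX)|\le\Lambda\nu_j(X)$ for every
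symmetric $X$. The regret bound (Lemma~\ref{lem:regret}) shows that, for each $j$, the
average over the $T$ rounds of $\tr(F_j(\rho_j-\rho_j^x))$ is at most
\[
4\alpha\Lambda^2+\frac{\ln(N+1)}{\alpha T}\le2\xi .
\]
Replacing $\rho_j$ by $\sigma_j$ adds at most $\Lambda\xi$. After summing over $j$, we
find a round in which
\begin{equation}\label{eq:upper}
\sum_{j=1}^\ell\tr\big(F_j(\sigma_j-\rho_j^x)\big)\le\ell(2+\Lambda)\xi
\le2\ell\Lambda\xi .
\end{equation}

\emph{A lower bound in that round.} Write $\Psi=\Psi_{\sigma_\ell}$. Sum by parts,
using $\sigma_0=\rho_0^x$. By~\eqref{eq:chain},
$\tr(S_j(\rho_j^x-\rho_{j-1}^x))=0$ for every $j$. So the left side
of~\eqref{eq:upper} equals
\[
\Lambda\sum_{j=1}^\ell\tr\big(S_j(\sigma_j-\sigma_{j-1})\big)
+\ip{\Psi-2by}{\Psi-\varphi}.
\]
The first term is at least $\Lambda\Gamma-\ell\Lambda\xi$. The second equals
\[
\norm\Psi_2^2-2b\ip y\Psi+2b\ip y\varphi-\ip\Psi\varphi\ \ge\ b^2-\ip\Psi\varphi ,
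\]
because $\norm\Psi_2^2-2b\norm\Psi_2\ge-b^2$. Comparing with~\eqref{eq:upper} yields
\[
\ip\Psi\varphi-\Lambda\Gamma\ge b^2-3\ell\Lambda\xi .
\]
Now $2\sqrt{\ell\Gamma}\le\Lambda\Gamma+\ell/\Lambda$. By Lemma~\ref{lem:round}, the
operator norm for the family output in this round is at least
\[
\ip\Psi\varphi-\Lambda\Gamma-\frac\ell\Lambda-2\ell\xi
\ \ge\ b^2-\frac\ell\Lambda-4\ell\Lambda\xi\ =\ b^2-\frac\gamma2 .
\]

\emph{Running time.} Each $\Theta_j$ is supported on the blocks of layers $j$ and
$j+1$, and on the row and column of $*$. It therefore has $O(ND)$ nonzero entries.
Its norm is at most $2\alpha\Lambda T=\poly(\ell\log(N)/\gamma)$. Hence
Lemma~\ref{lem:sketch} applies, with $r=\poly(D\ell\log(N)/\gamma)$. The remaining
steps use only the blocks and the column $*$ of each $\sigma_j$, and perform linear
algebra on $O(n\ell)$ matrices of dimension at most $r$. The total time is
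$N\poly(D\ell\log(N)/\gamma)$; numerical precision is discussed in
Appendix~\ref{app:aux}. The deterministic version of Lemma~\ref{lem:sketch} gives the
last assertion.
\end{proof}

\section{Choosing Parameters}\label{sec:params}

\begin{proof}[Proof of Lemma~\ref{lem:params}]
The inner degree must balance a constant loss per step against the size of the
registers.

\medskip\noindent\textbf{The inner degree.}\enspace
Let $c=\max\{8,\lceil\sqrt{L/\log_2L}\rceil\}$, and let $p$ be the least prime
congruent to $1$ modulo $2^c$. Put $d=p+1$ and $\lambda=2/\sqrt d$. Then $d\ge256$, and
Linnik's theorem (Fact~\ref{fact:linnik}) gives $\log d=\Theta(\sqrt{L/\log L})$.

\medskip\noindent\textbf{The walk length.}\enspace
Let $t$ be the least integer with $(4/\sqrt d)^t\le\eps$. As
$4/\sqrt d\le d^{-1/4}$, we have $t\le1+4L/\log_2d=O(\sqrt{L\log L})$. Minimality of
$t$ gives
\begin{equation}\label{eq:t}
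d^{t-1}<16^{t-1}\eps^{-2}.
\end{equation}

\noindent\textbf{The registers.}\enspace
Let $s=\lceil\log_2(t+1)\rceil=O(\log L)$. Let $a$ be the least even integer with
$(1-\eta/2)^{a/2}\le\lambda$. Then $a=O(\log d)$, and $m=d_0^a=d^{O(1)}$.

\medskip\noindent\textbf{The inner graph.}\enspace
Let $q$ be the least prime congruent to $1$ modulo $4pm^s$. Linnik's theorem gives
$q=d^{O(s)}$. By quadratic reciprocity, $p$ is a square modulo $q$. Take
$Z=\mathrm{PSL}_2(\mathbb F_q)$ with the $d$ generators of Fact~\ref{fact:lps}. Then
$\norm{A_H-\Pi}\le2\sqrt p/(p+1)\le\lambda$, so~\eqref{eq:inner} holds. The diagonal
subgroup of $Z$ is cyclic of order $(q-1)/2$, a multiple of $m^s$. It therefore
contains the required element $\omega$.

\medskip\noindent\textbf{Bias and rate.}\enspace
By Lemma~\ref{lem:spectral}, $W$ is an $\eps$-matrix parity sampler. Its arity is
$ta+a_0=O(L)$. Using $|Z|\le q^3$ and~\eqref{eq:t},
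\[
D=|Z|\,d^{t-1}d_0^{a_0}\le\eps^{-2}\cdot2^{O(t+s\log d)}
=\eps^{-2}\cdot2^{O(\sqrt{L\log L})}.
\]
Also $|Z|\ge d$, so $D\ge d^t\ge\eps^{-2}$. The primes, the generators, the element
$\omega$ and the registers can all be found by enumeration in time $\poly(q)$. Since
$q\le N$, the collection is computed in time $\poly(N)$.
\end{proof}

\appendix

\section{Auxiliary Results for the Covering Algorithm}\label{app:aux}

The regret bound and the sketch are standard tools (see~\cite{AK07}). We prove the
versions that we need.

\begin{lemma}[Regret]\label{lem:regret}
Let $F^1,\dots,F^T$ be symmetric $\Omega\times\Omega$ matrices of norm at most $c$, and
let $0<\alpha\le1/c$. Put $\Theta^\tau=-\alpha\sum_{\tau'<\tau}F^{\tau'}$ and
$\rho^\tau=e^{\Theta^\tau}/\tr e^{\Theta^\tau}$. For every density matrix $\rho$,
\[
\frac1T\sum_{\tau=1}^T\tr\big(F^\tau(\rho^\tau-\rho)\big)
\le\alpha c^2+\frac{\ln(N+1)}{\alpha T}.
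\]
\end{lemma}

\begin{proof}
We have $e^{-\alpha F^\tau}\preceq(1+\alpha^2c^2)I-\alpha F^\tau$. By the
Golden--Thompson inequality,
\[
\tr e^{\Theta^{\tau+1}}\le\tr\big(e^{\Theta^\tau}e^{-\alpha F^\tau}\big)
\le\tr e^{\Theta^\tau}\cdot\exp\big(\alpha^2c^2-\alpha\tr(F^\tau\rho^\tau)\big).
\]
Initially $\tr e^{\Theta^1}=N+1$. At the end,
$\ln\tr e^{\Theta^{T+1}}\ge\lambda_{\max}(\Theta^{T+1})\ge\tr(\Theta^{T+1}\rho)$.
Taking logarithms and summing over $\tau$ proves the lemma.
\end{proof}

\begin{lemma}[Sketching]\label{lem:sketch}
Let $\Theta$ be symmetric, with $O(ND)$ nonzero entries and $\norm\Theta\le c$, where
$c\ge1$. Let $\rho=e^\Theta/\tr e^\Theta$. Let $\xi,\delta\in(0,1)$, and put
$r=\lceil2D(24/\xi\delta)^2\rceil$. In time $N\poly(rc\log N)$ one can compute
$V\in\R^{\Omega\times r}$ with $\norm V_F=1$ such that, for any fixed $j$,
\[
\Pr\big[\nu_j(VV^{\mathsf T}-\rho)\le\xi\big]\ge1-\delta .
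\]
With $r=N+1$, such a $V$ can be computed deterministically in time $\poly(Nc/\xi)$.
\end{lemma}

\begin{proof}
Let $Y\in\pmo^{\Omega\times r}$ be uniform, and put
$\sigma'=\rho^{1/2}YY^{\mathsf T}\rho^{1/2}/r$. Then $\E\sigma'=\rho$. For a uniform
sign vector $z$ and fixed vectors $e,f$,
\[
\operatorname{Var}\big[(e^{\mathsf T}z)(f^{\mathsf T}z)\big]
=\sum_{i<i'}(e_if_{i'}+e_{i'}f_i)^2\le2|e|^2|f|^2 .
\]
Hence the entry $\sigma'(w,w')$ has variance at most $2\rho(w,w)\rho(w',w')/r$, for all
$w,w'\in\Omega$. On a block $B$, the trace norm is at most $\sqrt D$ times the
Frobenius norm. The expected trace norm of the error on $B$ is therefore at most
$\sqrt{2D/r}\sum_{w\in B}\rho(w,w)$. Summing over the blocks,
\[
\E\norm{\Pc_i(\sigma'-\rho)}_1\le\sqrt{2D/r}\qquad(i=j,j+1).
\]
Similarly,
$\E\norm{\Psi_{\sigma'-\rho}}_2^2\le(8/r)\,\rho(*,*)(1-\rho(*,*))\le2/r$. Altogether,
$\E\nu_j(\sigma'-\rho)\le3\sqrt{2D/r}$.

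Let $\sigma=\sigma'/\tr\sigma'$. We have $|\tr\sigma'-1|\le\nu_j(\sigma'-\rho)$ and
$\nu_j(\sigma)\le3$. Since $\sigma'-\sigma=(\tr\sigma'-1)\sigma$, it follows that
$\nu_j(\sigma-\rho)\le4\nu_j(\sigma'-\rho)$. By Markov's inequality,
$\nu_j(\sigma-\rho)\le\xi/2$ except with probability $24\sqrt{2D/r}/\xi\le\delta$.

The matrix $e^{\Theta/2}Y/\lVert e^{\Theta/2}Y\rVert_F$ is a factor of $\sigma$. To
compute it approximately, replace $e^{\Theta/2}$ by a Taylor polynomial of degree
$O(c+\log(1/\xi))$ whose error is at most $e^{-c/2}\xi/24$ in operator norm. As
$\lVert e^{\Theta/2}Y\rVert_F\ge e^{-c/2}\norm Y_F$, the normalized factor changes by at
most $\xi/12$ in Frobenius norm. This changes $\sigma$ by at most $\xi/6$ in trace norm,
and so by at most $\xi/2$ in $\nu_j$. Evaluating the polynomial on $Y$ requires only
multiplications by the sparse matrix $\Theta$.

For the deterministic version take $Y=I$, so that the exact factor gives $\sigma=\rho$.
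\end{proof}

\paragraph{Numerical precision.}
Each numerical step above is required only to reach a stated additive accuracy: $\xi$
in Algorithm~\ref{alg:cover}, and $\eta/4$ in Lemma~\ref{lem:extract}. Lemma
\ref{lem:regret} applies to whichever matrices $F_j$ are actually computed, so errors do
not accumulate from round to round. The decompositions are needed only up to a small
residual, so no spectral gap is assumed. All intermediate quantities are bounded by
$\exp(\poly(D\ell\log(N)/\gamma))$, and so are the inverses of the normalizing factors.
Thus $\poly(D\ell\log(N)/\gamma)$ bits per number suffice, which is within the stated
running times. In particular, the orthogonal matrices are stored as approximations to
this precision. They are used only in Lemma~\ref{lem:extract}, where the gap between
$7\eta/4$ and $2\eta$ absorbs the error.

\section{Explicit Structures and Cited Results}\label{app:explicit}

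\begin{proof}[Proof of Fact~\ref{fact:base}]
Spielman~\cite{Spi96} gives a constant $\delta_0>0$ and, for every $k$, an explicit
linear code of dimension at least $k$ and length $n_0=O(k)$ that can be encoded, and
decoded from a $\delta_0$ fraction of errors, in linear time. Restrict to a subcode of
dimension $k$ by fixing message bits. Append coordinates equal to $+1$ until the length
is a perfect square $n$ with $2n_0\le n\le8n_0$. The resulting code corrects a
$\delta_0/8$ fraction of errors. Each of its nontrivial codewords has between a
$\delta_0/4$ and a $1/2$ fraction of its coordinates equal to $-1$. So (a) holds with
$\eta=\delta_0/16$. On other inputs, we stop the decoder after $O(n)$ steps and check
its output by encoding.

The Margulis--Gabber--Galil graph on $\mathbb Z_{\sqrt n}^2$ is given by eight
permutations, closed under inversion, and its nontrivial normalized eigenvalues have
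absolute value at most $5\sqrt2/8<1$ (see~\cite[Section~8]{HLW06}). A constant power of
this graph gives (b).
\end{proof}

\begin{fact}[Ramanujan Graphs~\cite{LPS88}]\label{fact:lps}
Let $p,q\equiv1\pmod4$ be distinct primes, with $p$ a square modulo $q$ and
$q>2\sqrt p$. In time $\poly(p,q)$ one can compute a symmetric set of $p+1$ generators of
$\mathrm{PSL}_2(\mathbb F_q)$ such that every adjacency eigenvalue of the Cayley graph on
the complement of the constants has absolute value at most $2\sqrt p$.
\end{fact}

\begin{fact}[Linnik~\cite{Lin44}]\label{fact:linnik}
For every $M\ge2$, the least prime congruent to $1$ modulo $M$ is at most $M^{O(1)}$.
\end{fact}

\begin{fact}[Matrix Expander Chernoff Bound~\cite{GLSS18}]\label{fact:chernoff}
Let $v_1,\dots,v_\mu$ be a stationary walk on a regular undirected graph whose nontrivial
normalized eigenvalues have absolute value at most $\lambda$. Let $F$ assign to each vertex
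a symmetric $r\times r$ matrix of norm at most $1$, with $\sum_vF(v)=0$. For
$\theta\in(0,1)$,
\[
\Pr\Big[\lambda_{\max}\Big(\frac1\mu\sum_iF(v_i)\Big)\ge\theta\Big]
\le r^2\exp\big(-\Omega((1-\lambda)\theta^2\mu)\big).
\]
\end{fact}

\begin{fact}[Powers--St{\o}rmer~\cite{PS70}]\label{fact:ps}
Positive semidefinite matrices $X$ and $Y$ satisfy
$\lVert X^{1/2}-Y^{1/2}\rVert_F^2\le\norm{X-Y}_1$.
\end{fact}

\end{document}
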